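\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\im}{\mathrm i}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\jx}{\langle x\rangle}
\numberwithin{equation}{section}

\title{On soliton resolution and the maximal trapped mass\\ for the defocusing NLS with a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation (NLS) with a Schwartz potential, for $H^1$ data of any size and without symmetry. In dimension $d\ge 9$ we exhibit an open set of potentials with a bound state for which every solution splits into a ground state and a free wave. In dimension $d\ge5$, for log-concave wells of any depth, we show that no solution retains more mass than the heaviest ground state. The proofs use virial identities whose weights are built from a zero energy state.
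\end{abstract}

\section{Introduction}

According to the \textit{Soliton Resolution Conjecture}, global solutions of dispersive equations should decouple into solitons and free radiation. For non-integrable Schr\"odinger equations with solitons, the literature offers two kinds of partial results.

Results of the first kind identify the asymptotic state under a smallness assumption. For the NLS with a potential, solutions small in $H^1$ are described in \cite{GNT} when there is one eigenvalue, and in \cite{CM15} when there are several and a Fermi Golden Rule holds. Nakanishi \cite{Nak} treated radial data of small mass and large energy, again with one eigenvalue. Cuccagna and Maeda \cite{CM17} carried his method over to an NLS--ODE model exhibiting the radiation damping of \cite{SW}. They regard this as a step towards soliton resolution in large regions of phase space, but the mass is still small.

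Results of the second kind need no smallness, but do not identify the part of the solution which fails to disperse, see \cite{Tao07,Tao08,LS,HJW}. The closest to us is Tao's paper \cite{Tao08} on
\begin{equation}\label{nls}
\im\dot u=-\Delta u+Vu+|u|^{p-1}u,\quad x\in\R^d,\quad d\ge5,\quad 1+\tfrac4d<p<1+\tfrac4{d-2}.
\end{equation}
For $d\ge11$ and radial $V\in C_c^\infty$, he proved that radial solutions approach, up to a free wave, a compact set independent of the data. He considered the identification of this set with the standing waves to be out of reach, and suggested that rigorous numerics might achieve it for specific $p$, $d$, $V$.

Here we prove soliton resolution for \eqref{nls}, for all data and for an open set of potentials $V\in\cS=\cS(\R^d,\R)$. The conserved mass and energy are
\[
\M(u)=\int|u|^2,\qquad \E(u)=\int|\nabla u|^2+V|u|^2+\tfrac2{p+1}|u|^{p+1}.
\]
For $m\in[0,\infty]$ the \textit{ground state} $Q_m$ is the unique nonnegative minimizer of $\E$ on $\{f\in\dot H^1\cap L^{p+1}:\M(f)\le m\}$, see Lemma \ref{lem:gs}. We set $Q_*=Q_\infty$ and $M_*=M_*(V)=\M(Q_*)$. The number $M_*$ is finite, and it is positive exactly when $-\Delta+V$ has a negative eigenvalue. For $0<m\le M_*$ we have $\M(Q_m)=m$ and
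\begin{equation}\label{gs}
-\Delta Q_m+VQ_m+Q_m^p=-\omega Q_m,\qquad\omega\ge0,
\end{equation}
so $e^{\im\omega t}Q_m$ solves \eqref{nls}. The branch ends at $Q_*$, where $\omega=0$.

For each $H^1$ solution, $e^{-\im t\Delta}u(t)$ has a weak limit $u_+\in H^1$ as $t\to+\infty$, see Section \ref{sec:lin}. We call $m(u)=\M(u)-\M(u_+)$ the \textit{trapped mass}.

\begin{definition}[Resolution]
A solution $u$ \textit{resolves} if $m(u)\le M_*$ and, for some real function $\vartheta$,
\[
\lim_{t\to+\infty}\|u(t)-e^{\im\vartheta(t)}Q_{m(u)}-e^{\im t\Delta}u_+\|_{H^1}=0 .
\]
It \textit{scatters} if it resolves with $m(u)=0$.
\end{definition}

We consider radial potentials $V_1\in\cS$ with the following properties.
\begin{itemize}
\item[(H1)] $H_1=-\Delta+V_1$ is nonnegative and $0$ is an eigenvalue. We denote by $\phi$ the positive normalized eigenfunction.
\item[(H2)] The function $r\mapsto\log\int_{|x|<r}\phi^2$ is concave.
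\end{itemize}

\begin{theorem}\label{thm:main}
Let $d\ge9$ and let $V_1$ satisfy {\rm(H1)--(H2)}. There is a neighborhood $\mathcal U$ of $V_1$ in $\cS$ such that, for every $V\in\mathcal U$, every $H^1$ solution of \eqref{nls} resolves.
\end{theorem}

Neither $V$ nor the data need to be radial. The potentials in $\mathcal U$ with a negative eigenvalue form a nonempty open set, and each of them carries a branch of solitons. We know of no published proof of resolution for all data for an equation \eqref{nls} which has solitons.

Our second theorem allows any number of eigenvalues. We call $G\in\cS$ a \textit{log-concave well} if $G\ge0$, $G\not\equiv0$, $G$ is radial and nonincreasing, and $s\mapsto\log G(e^s)$ is concave where $G>0$. Examples are $e^{-|x|^2}$ and the bump $\exp(-1/(1-|x|^2))$ on the unit ball. Let $\lambda_1>0$ be the largest $\lambda$ with $-\Delta-\lambda G\ge0$.

\begin{theorem}\label{thm:mass}
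Let $d\ge5$ and $V=-\lambda G$, with $G$ a log-concave well and $\lambda>0$.
\begin{enumerate}
\item If $\lambda\le\lambda_1$, every $H^1$ solution scatters.
\item If $\lambda>\lambda_1$, every $H^1$ solution satisfies $m(u)\le M_*$. If $m(u)=M_*$, then $u$ resolves.
\item If $\lambda>\lambda_1$ and $d\ge9$, there is $\delta>0$ such that every $H^1$ solution with $m(u)>M_*-\delta$ resolves. So does every $H^1$ solution with $\E(u)<\E(Q_*)+\delta$, whatever its mass.
\end{enumerate}
\end{theorem}

\begin{remark}
The threshold in (1) and the constant in (2) are sharp, as $u=Q_*$ shows. Earlier large data scattering results ask that the attractive part of $V$ be small, see for instance \cite{Hong}. Part (2) gives $\limsup_{t\to\infty}\int_{|x|<R}|u|^2\le M_*$ for all $R$. This is the analogue for \eqref{nls} of the mass bound in Conjecture 2 of Lenzmann and Lewin \cite{LL} on Hartree atoms. For that model they proved a time averaged bound with a non-sharp constant.
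\end{remark}

\begin{remark}
By Lemma \ref{lem:theta}, $V_1=-\lambda_1G$ satisfies (H1)--(H2) for every log-concave well. Other examples are $V_1=\Delta\phi/\phi$, where $\phi>0$ is smooth, radial and equal to $cr^{2-d}$ for large $r$, and $r^{d-1}\phi^2$ is log-concave up to its maximum and nonincreasing afterwards; (H2) then follows as in \eqref{convex}. Such potentials may have arbitrarily high barriers.
\end{remark}

\begin{remark}
We do not estimate the size of $\mathcal U$. For deep wells we do not classify the solutions with $0<m(u)\le M_*-\delta$. The three dimensional setting of \cite{Nak,CM15,CM17} is not covered: there $Q_*\notin L^2$, so the trapped mass has no universal bound.
\end{remark}

We now outline the proofs. As in \cite{Tao07,Tao08}, the problem reduces to the study of solutions with relatively compact orbit. We apply virial identities to them. Instead of the power weights of \cite{Tao08,LL} we use solutions of
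\[
\phi^{-2}\operatorname{div}(\phi^2\nabla a)=1,\qquad\text{respectively}\qquad Q_*^{-2}\operatorname{div}(Q_*^2\nabla a)=\sigma,
\]
where $(-\Delta+V+pQ_*^{p-1})(\sigma Q_*)=Q_*$. Weights built from a soliton are familiar from linearized problems, see \cite{Martel,KMM}. Here they have a sign for the full equation. For the second weight the terms linear in $|u|^2-Q_*^2$ add up to the difference of the masses, and the rest is convex. For decaying solutions of any size this gives
\[
\frac{d^2}{dt^2}\int a|u|^2\ \ge\ \M(u)-M_*+c\,\big(\E(u)-\E(Q_*)\big),\qquad c>0,
\]
which is the source of Theorem \ref{thm:mass}.

The first weight shows that compact solutions are small when $V$ is near $V_1$. Small data theory cannot then be quoted, because its threshold depends on $V$ and because there is no spectral gap at $Q_*$. We compare a compact solution with the ground state of the same mass through an estimate which needs no gap. If no such ground state exists, the solution oscillates at a small positive energy and must radiate. In this last step the condition $\int V_1\phi\neq0$, which always holds, plays the role of the Fermi Golden Rule hypothesis of \cite{CM17}.

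Section \ref{sec:prel} fixes the notation and describes the ground states. Section \ref{sec:lin} contains the linear estimates, and Section \ref{sec:comp} the reduction to compact solutions. The virial identities are in Section \ref{sec:vir}. In Section \ref{sec:rig} we classify compact solutions, and in Section \ref{sec:end} we deduce the theorems.

\section{Notation and preliminary results}\label{sec:prel}

We write $r=|x|$, $\jx=(1+r^2)^{1/2}$, $(f|g)=\int f\bar g$, $\|f\|_q=\|f\|_{L^q}$, $2^*=2d/(d-2)$ and $N(u)=|u|^{p-1}u$. Radial functions are identified with their profiles. In Sections \ref{sec:prel} and \ref{sec:comp} the constants $C$ are uniform for $V$ in bounded subsets of $\cS$. We use the following known facts.
\begin{itemize}
\item[(K1)] Equation \eqref{nls} defines a continuous global flow on $H^1$ which conserves $\M$ and $\E$. Solutions are unique in $L^\infty_tH^1$. See \cite{Caz}.
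\item[(K2)] If $V=0$, then $e^{-\im t\Delta}u(t)$ converges in $H^1$ as $t\to+\infty$ for every solution \cite{GV}.
\item[(K3)] $-\Delta+V$ has no positive eigenvalues. An eigenvalue at the bottom of the spectrum is simple and has a positive eigenfunction \cite[Ch.~XIII]{RS}.
\item[(K4)] If $f_n$ is bounded in $H^1$ and $f_n(\cdot+x_n)\wto0$ for every sequence $x_n$, then $f_n\to0$ in $L^q$ for $2<q<2^*$ \cite{Lions}.
\item[(K5)] Let $W=O(r^{-2-\gamma})$ be radial and continuous, with $\gamma>0$. If $0<\Phi\in L^2$ is radial and $\Delta\Phi=W\Phi$, then $r^{d-2}\Phi\to c>0$ and $r\Phi'/\Phi\to2-d$ as $r\to\infty$. This is Levinson's theorem \cite[Ch.~3]{CL} in the variable $\log r$.
\end{itemize}

\begin{lemma}\label{lem:gs}
The minimizers $Q_m$ exist and are unique, and the following hold.
\begin{enumerate}
\item If $Q_m\neq0$, it is smooth and positive and solves \eqref{gs}, with $\omega=0$ for $Q_*$.
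\item $Q_m\le C\min\{\|Q_m\|_2,\|Q_m\|_{p+1}\}\jx^{2-d}$ and $\|Q_m\|_{H^1}\le C\|Q_m\|_2$.
\item $M_*$ is finite and continuous in $V\in\cS$. For $m\le M_*$ we have $\M(Q_m)=m$, and $Q_{M_*}=Q_*$.
\item If $\E(f_n)\to\E(Q_*)$, a subsequence converges weakly in $\dot H^1\cap L^{p+1}$ to some $e^{\im\vartheta}Q_*$. If also $\M(f_n)\le M_*$, it converges in $H^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\int V|f|^2|\le C\|f\|_{p+1}^2$, so $\E$ is coercive on $\dot H^1\cap L^{p+1}$. It is weakly lower semicontinuous, $\E(|f|)\le\E(f)$, and $\rho\mapsto\E(\sqrt\rho)$ is strictly convex, as in \cite{BBL}. This gives existence and uniqueness. Claim (1) follows from the Lagrange multiplier rule, elliptic regularity and the maximum principle.

By \eqref{gs}, $Q_m\le(-\Delta)^{-1}(|V|Q_m)$. Finitely many applications of the Hardy--Littlewood--Sobolev inequality bound $\|Q_m\|_\infty$ by either norm in (2). One more use of the inequality for $Q_m$ gives the factor $\jx^{2-d}$. The $H^1$ bound follows from $\E(Q_m)\le0$.

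Since $d\ge5$, (2) gives $M_*<\infty$. If $V_n\to V$, the corresponding $Q_*$ form a minimizing sequence for the energy with potential $V$. They converge in $L^2_{loc}$ by uniqueness, and then in $L^2$ by (2). If $\M(Q_m)<m\le M_*$, then $Q_m\ne Q_*$, and for small $t>0$ the density $(1-t)Q_m^2+tQ_*^2$ has mass below $m$ and energy below $\E(Q_m)$. This is impossible, so (3) holds.

In (4) a weak limit $f$ is a minimizer. Hence $|f|=Q_*$ and $\|\nabla f\|_2=\|\nabla|f|\|_2$, so $f=e^{\im\vartheta}Q_*$. Each term of $\E(f_n)$ converges to the corresponding term of $\E(f)$. If $\M(f_n)\le M_*$, the masses converge too.
\end{proof}

\section{Linear estimates}\label{sec:lin}

Fix $2<\nu_1<d/2<\nu_2$, so close to $d/2$ that $2<(p-1)\nu_j<2^*$. Set
\[
\frac1{\alpha_j}=\frac12+\frac1{\nu_j},\quad \gamma_j=\frac d{\nu_j},\quad Y=L^{\alpha_1}\cap L^{\alpha_2},\quad Z=L^{\nu_1}\cap L^{\nu_2}.
\]
Then $\gamma_2<2<\gamma_1$. The H\"older, Sobolev and dispersive inequalities give
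\begin{equation}\label{basic}
\begin{gathered}
\|cg\|_Y\le\|c\|_Z\|g\|_2,\qquad\||f|^{p-1}\|_Z\le C\|f\|_{H^1}^{p-1},\\
|(e^{\im t\Delta}g|h)|\le C|t|^{-\gamma_j}\|g\|_{\alpha_j}\|h\|_{\alpha_j}.
\end{gathered}
\end{equation}
If $d\ge9$, then $2d/(d+4)>d/(d-2)$, and we also require
\begin{equation}\label{dim}
\jx^{2-d}\in Y .
\end{equation}

Let $f:\R\to L^2$ be bounded and weakly continuous, and let its \textit{source} $F=\im\dot f+\Delta f$ belong to $L^\infty(\R,Y)$. For a Schwartz function $\psi$,
\begin{equation}\label{test}
\frac d{dt}(f|e^{\im t\Delta}\psi)=-\im(F|e^{\im t\Delta}\psi).
\end{equation}
Hence $e^{-\im t\Delta}f(t)$ has weak limits $f_\pm$ as $t\to\pm\infty$, and
\begin{equation}\label{rate}
|(e^{-\im t\Delta}f(t)-f_\pm|\psi)|\le C_\psi|t|^{1-\gamma_1}\|F\|_{L^\infty Y}\quad\text{for }\pm t\ge1 .
\end{equation}
By \eqref{basic} this applies to solutions of \eqref{nls} and to their first derivatives in $x$. We call $f$ \textit{nonradiating} if $f_+=f_-=0$. This is the case if $f(\R)$ is relatively compact in $L^2$, because $e^{\im t\Delta}\psi\wto0$.

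We say that $g_n\to g$ \textit{tightly} if $g_n\wto g$ in $L^{\alpha_1}$ and $\sup_n\|g_n\|_{L^{\alpha_1}(|x|>R)}\to0$ as $R\to\infty$. If $c_n\to c$ in $Z$ and $h_n\wto h$ in $L^2$, then $c_nh_n\to ch$ tightly. The next lemma is a form of the double Duhamel argument of \cite{Tao07}.

\begin{lemma}\label{lem:dd}
Let $f_n$, $g_n$ be bounded in $L^\infty L^2$, with a common source $F_n$ bounded in $L^\infty Y$, and with $(f_n)_+=(g_n)_-=0$. Suppose that, for every $t$, both $f_n(t)$ and $g_n(t)$ converge weakly to $f(t)$, and $F_n(t)\to F(t)$ tightly. Then $f$ is nonradiating with source $F$, and $(f_n(t)|g_n(t))\to\|f(t)\|_2^2$. In particular, if $f_n=g_n$, then $f_n(t)\to f(t)$ in $L^2$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{test} and \eqref{rate}. For the second we use
\begin{equation}\label{dd}
(f_n(t)|g_n(t))=-\int_t^\infty\!\!\int_{-\infty}^t(e^{\im(s'-s)\Delta}F_n(s)|F_n(s'))\,ds'\,ds .
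\end{equation}
The integrand is $O(\min_j|s-s'|^{-\gamma_j})$, which is integrable on the quadrant. To prove \eqref{dd}, apply $e^{\epsilon\Delta}$ to Duhamel's formulas for $f_n$ on $[t,S]$ and for $g_n$ on $[S',t]$, and take the inner product. Then let $\epsilon\to0$, $S\to\infty$ and $S'\to-\infty$, in this order. The same formula holds for $\|f(t)\|_2^2$, with $F$ in place of $F_n$.

For $\tau\ne0$ the kernel of $e^{\im\tau\Delta}$ is continuous, so $1_{|x|<R}\,e^{\im\tau\Delta}1_{|x|<R}$ is compact from $L^{\alpha_1}$ to its dual. By tight convergence the integrand in \eqref{dd} converges pointwise. We conclude by dominated convergence.
\end{proof}

A sequence bounded in $L^\infty L^2$ with sources bounded in $L^\infty Y$ is weakly equicontinuous. So it has a subsequence which converges weakly at every time. We use this without further comment.

\begin{lemma}\label{lem:H1}
Assume {\rm(H1)}. If $\xi$ is nonradiating and $\im\dot\xi=H_1\xi+e$, then
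\[
\|\xi\|_{L^\infty L^2}\le C\|e\|_{L^\infty Y}+C\sup_t|(\xi(t)|\phi)| .
\]
\end{lemma}

\begin{proof}
Otherwise there are $\xi_n$ with $\|\xi_n\|_{L^\infty L^2}=1$ for which the right hand side tends to $0$. After a time translation, $\|\xi_n(0)\|_2\ge1/2$. Along a subsequence $\xi_n(t)\wto\xi(t)$ for all $t$, and the sources converge tightly to $V_1\xi(t)$. By Lemma \ref{lem:dd}, $\xi(t)=e^{-\im tH_1}\xi(0)$ is nonzero and nonradiating. It is orthogonal to $\phi$.

Lemma \ref{lem:dd}, applied to time translates of $\xi$, shows that $\xi(\R)$ is relatively compact in $L^2$. A relatively compact orbit of a unitary group lies in the closed span of the eigenvectors. By (H1) and (K3) this span is $\mathbb C\phi$, a contradiction.
\end{proof}

\section{Compact solutions}\label{sec:comp}

A solution $U$ of \eqref{nls} is \textit{compact} if $U(\R)$ is relatively compact in $H^1$. For radial solutions the next statement is due to Tao \cite{Tao07,Tao08}. We include the version that we need.

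\begin{proposition}\label{prop:comp}
Let $u$ be an $H^1$ solution and $t_n\to+\infty$. Along a subsequence, $u(t_n)-e^{\im t_n\Delta}u_+\to U(0)$ in $H^1$, where $U$ is a compact solution with $\M(U)=m(u)$ and $\E(U)\le\E(u)$.
\end{proposition}

\begin{proof}
Set $v(t)=u(t)-e^{\im t\Delta}u_+$. Let either $x_n=0$ or $|x_n|\to\infty$. The functions $u_n=u(t_n+\cdot,x_n+\cdot)$ are bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$. Along a subsequence, $u_n(t)\wto U(t)$ in $H^1$ for all $t$. By Rellich's theorem and (K1), $U$ is a solution of \eqref{nls}, with $V$ replaced by $0$ if $|x_n|\to\infty$. The same translates of a free wave tend weakly to $0$ by dispersion. Hence \eqref{rate}, applied to the translates of $v$, gives $U_+=0$. If $|x_n|\to\infty$, then $U=0$ by (K2).

Let $\chi\in C_c^\infty$ equal $1$ near $0$. By the above and (K4), $(1-\chi(\cdot/R_n))u(t_n)\to0$ in $L^q$, for $2<q<2^*$ and all $t_n,R_n\to\infty$. From now on $x_n=0$. It follows that $u_n(t)\to U(t)$ in these $L^q$ for every $t$. So $|u_n(t)|^{p-1}$ and the differential $N'(u_n(t))$ converge in $Z$. Therefore the sources of $u_n$ and of $\nabla u_n$ converge tightly at every time.

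We apply Lemma \ref{lem:dd} to $f_n=v(t_n+\cdot)$ and $g_n=u_n-e^{\im(t_n+\cdot)\Delta}u_-$. Since
\[
(f_n(t)|f_n(t)-g_n(t))=(e^{-\im(t_n+t)\Delta}u(t_n+t)-u_+|u_--u_+)\to0,
\]
we get $\|f_n(t)\|_2\to\|U(t)\|_2$. The same argument applies to $\nabla f_n$. Thus $v(t_n+t)\to U(t)$ in $H^1$.

As $t_n$ was arbitrary, the set of limit points of $v(t)$ for $t\to+\infty$ is compact in $H^1$. It contains $U(\R)$. Finally $\M(v(t))\to\M(u)-\M(u_+)$, and $\E$ is weakly lower semicontinuous.
\end{proof}

For a real weight $a$ we set $J_a(f)=2\Im\int\bar f\,\nabla a\cdot\nabla f$ and
\begin{align*}
K^0_a(f)&=\int4\nabla^2a(\nabla f,\nabla\bar f)-\Delta^2a\,|f|^2,\\
K_a(f)&=K_a^0(f)-2\int\nabla a\cdot\nabla V\,|f|^2+\tfrac{2(p-1)}{p+1}\int\Delta a\,|f|^{p+1}.
\end{align*}
If $a\in C^4$ has bounded derivatives of orders $1$ to $4$, the virial identity states that $\frac d{dt}J_a(u)=K_a(u)$ for $H^1$ solutions, see \cite{Tao08}.

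Given a compact solution $U$, let $\mu$ be a weak limit, along some $T\to\infty$, of the measures $\frac1T\int_0^T\delta_{U(t)}dt$. It is a flow invariant probability measure on $\overline{U(\R)}$. Every point of $\overline{U(\R)}$ generates a compact solution with the mass and energy of $U$. For $a$ as above, $J_a(U)$ is bounded and $K_a$ is continuous on $H^1$, so
\begin{equation}\label{avg}
\int K_a(f)\,d\mu(f)=0 .
\end{equation}
We call $a\in C^4$ \textit{admissible} if $|\nabla^ja|\le C\jx^{d-1-j}$ for $0\le j\le4$. We also set
\[
\cN_0(f)=\int\jx^{d-3}|\nabla f|^2+\jx^{d-5}|f|^2,\qquad\cN(f)=\cN_0(f)+\int\jx^{d-3}|f|^{p+1}.
\]
The next proof uses a truncation of the power weights studied in \cite{Tao08,LL}.

\begin{lemma}\label{lem:mom}
Let $U$ be a compact solution of mass $m$. Then \eqref{avg} holds for all admissible $a$, and
\[
m\le C\int\|f\|_{p+1}^2\,d\mu,\qquad\int\cN(f)\,d\mu\le Cm,\qquad\sup_t\|U(t)\|_{H^1}^2\le Cm .
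\]
\end{lemma}

\begin{proof}
Let $a$ be radial, with $b=a'$ given by $b(0)=0$ and $b'=r^{d-3}e^{-\epsilon r}$. Then \eqref{avg} holds, and $rb'/(d-2)\le b\le r^{d-2}$. Put $g=(r^{d-1}b')^{1/2}$. From
\[
\Delta^2a=b'''+\frac{2(d-1)}rb''+(d-1)(d-3)\Big(\frac{b'}{r^2}-\frac b{r^3}\Big)
\]
we compute
\[
\frac{4g''}g-\frac{\Delta^2a}{b'}=(\log b')''+(d-1)(d-3)\frac b{r^3b'}\ge\frac{d-3}{(d-2)r^2}.
\]
On each ray, $\int g^2|\partial_rf|^2dr=\int(|\partial_r(gf)|^2+gg''|f|^2)\,dr$. The angular part of $\nabla^2a$ is nonnegative. Therefore
\[
K_a^0(f)\ge\frac{d-3}{d-2}\int r^{d-5}e^{-\epsilon r}|f|^2 .
\]
We insert this in \eqref{avg} and let $\epsilon\to0$. This gives
\begin{equation}\label{mom}
\iint r^{d-5}|f|^2\,dx\,d\mu\le C\iint r^{d-2}|\nabla V||f|^2\,dx\,d\mu .
\end{equation}
With H\"older's inequality, used also on the unit ball, we get the first bound.

The right hand side of \eqref{mom} is at most $Cm$. Moreover $\nabla^2a\ge b'/(d-2)$, and $|\Delta^2a|\le Cr^{d-5}$ uniformly in $\epsilon$. So \eqref{avg} also gives
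\[
\iint r^{d-3}(|\nabla f|^2+|f|^{p+1})\,dx\,d\mu\le Cm .
\]
The unit ball is covered by \eqref{avg} with $a=\jx$. This proves the second bound. It implies $\E(U)=\int\E\,d\mu\le Cm$, whence the third. For admissible $a$, apply \eqref{avg} to $\chi(\cdot/R)a$ and let $R\to\infty$, using the second bound and dominated convergence.
\end{proof}

\section{Virial identities}\label{sec:vir}

In this section $(\Phi,W)$ is one of the following pairs:
\begin{itemize}
\item $(\phi,V_1)$, where $V_1$ satisfies (H1);
\item $(Q,V+Q^{p-1})$, where $V=-\lambda G$, $G$ is a log-concave well, $\lambda>\lambda_1$ and $Q=Q_*$.
\end{itemize}
In the second case $Q$ is radial and nonincreasing, by rearrangement and uniqueness, and we write $q=(p-1)Q^{p-1}$. In both cases $\Delta\Phi=W\Phi$. Since $(d-2)(p-1)>2$, Lemma \ref{lem:gs} shows that (K5) applies. We set
\[
\Delta_\Phi=\Delta+2\nabla\log\Phi\cdot\nabla,\qquad Df=\nabla f-f\nabla\log\Phi,
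\]
\[
w=r^{d-1}\Phi^2,\qquad\theta=-\frac{r\Phi'}\Phi,\qquad y=\frac{w'}w=\frac{d-1-2\theta}r .
\]
Then $\int|\nabla f|^2+W|f|^2=\int|Df|^2$ for $f\in H^1$, and
\begin{equation}\label{ric}
r\theta'=-r^2W-\theta(d-2-\theta).
\end{equation}
As $r\to\infty$ we have $w\sim cr^{3-d}$, $\theta\to d-2$ and $|W|+r|W'|=O(r^{-2})$. By \eqref{ric}, $y^{(j)}=O(r^{-1-j})$ for $j\le2$.

\begin{lemma}\label{lem:weight}
Let $\sigma>0$ be smooth, radial and nondecreasing, with $\sigma^{(j)}=O(r^{2-j})$ at infinity for $j\le2$. Let $a$ be the radial solution of $\Delta_\Phi a=\sigma$ with $a(0)=0$. Then $a$ is admissible, and for $\cN_0(f)<\infty$
\begin{equation}\label{gsrep}
K_a^0(f)-2\int\nabla a\cdot\nabla W\,|f|^2=\int4\nabla^2a(Df,\overline{Df})-\Delta_\Phi\sigma\,|f|^2 .
\end{equation}
Moreover $\nabla^2a\ge c_0$ for some $c_0>0$, provided that
\begin{equation}\label{star}
y(s)>y(r)\quad\text{whenever }0<s<r\text{ and }y(r)>0 .
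\end{equation}
\end{lemma}

\begin{proof}
The function $a$ is smooth by elliptic regularity. We have $b:=a'=w^{-1}\int_0^rw\sigma=O(r^{d-2})$ and $b'=\sigma-yb$. Differentiating this twice shows that $a$ is admissible.

Let $\ell=\log\Phi$ and $f\in C_c^\infty$. An integration by parts gives
\[
\int4\nabla^2a(Df,\overline{Df})=\int4\nabla^2a(\nabla f,\nabla\bar f)+S|f|^2,
\]
where $S=4\nabla\Delta a\cdot\nabla\ell+4\nabla^2a:\nabla^2\ell+4\nabla^2a(\nabla\ell,\nabla\ell)$. On the other hand, $W=\Delta\ell+|\nabla\ell|^2$ gives $\Delta_\Phi^2a=\Delta^2a+2\nabla a\cdot\nabla W+S$. This proves \eqref{gsrep} for $f\in C_c^\infty$. Both sides are continuous for the norm $\cN_0^{1/2}$, so the general case follows by density.

The eigenvalues of $\nabla^2a$ are $b'$ and $b/r$, so it remains to show $\inf b'>0$. We have $b'(0)=\sigma(0)/d$. Where $y\le0$, and in particular for large $r$, we have $b'\ge\sigma(0)$. If $y(r)>0$, then \eqref{star} gives
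\begin{equation}\label{convex}
y(r)\int_0^rw\sigma<\sigma(r)\int_0^ryw=\sigma(r)w(r),
\end{equation}
that is, $b'(r)>0$.
\end{proof}

We denote by $a_0$ the weight corresponding to $\sigma=1$.

\begin{proposition}\label{prop:small}
Assume {\rm(H1)--(H2)} and let $V_n\to V_1$ in $\cS$. If $U_n$ is a compact solution for the potential $V_n$, then $\M(U_n)\to0$.
\end{proposition}

\begin{proof}
Take $\Phi=\phi$. Since $a_0'=w^{-1}\int_0^rw$, hypothesis (H2) says that $a_0''\ge0$. Also $\inf a_0'/r>0$. So $a_0$ is convex and $\inf\Delta a_0>0$. By \eqref{avg} and \eqref{gsrep}, a compact solution for any potential $V\in\cS$ satisfies
\begin{equation}\label{crit}
\int\|f\|_{p+1}^{p+1}\,d\mu\le C\iint\nabla a_0\cdot\nabla(V-V_1)\,|f|^2\,dx\,d\mu .
\end{equation}
Let $m_n=\M(U_n)$. For $V=V_n$ the right hand side is $o(1)m_n$. Lemma \ref{lem:mom} and Jensen's inequality give $m_n\le C(o(1)m_n)^{2/(p+1)}$. Hence $m_n\to0$.
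\end{proof}

\begin{lemma}\label{lem:theta}
Let $G$ be a log-concave well. Then $-\lambda_1G$ satisfies {\rm(H1)--(H2)}. For every $\lambda>\lambda_1$, condition \eqref{star} holds for $\Phi=Q$.
\end{lemma}

\begin{proof}
The supremum $1/\lambda_1$ of $\int G|f|^2/\int|\nabla f|^2$ on $\dot H^1$ is attained at a positive function. This function is $O(\jx^{2-d})$ by the proof of Lemma \ref{lem:gs}(2), so (H1) holds. The eigenfunction $\phi$ is radial and superharmonic, hence nonincreasing. By Lemma \ref{lem:weight}, (H2) follows from \eqref{star} for $\Phi=\phi$.

For both choices of $\Phi$ we claim that $\theta'\ge0$ wherever $\theta<d-2$. This implies \eqref{star}. Indeed, if $y(r)>0$, then $\theta(r)<(d-1)/2<d-2$, and the claim gives $\theta(s)\le\theta(r)$ for all $s<r$.

Suppose that the claim fails at some point. We use the variable $s=\log r$ and let $(s_1,s_2)$ be the component of $\{\theta_s<0\}$ containing that point. It is bounded, because $\theta\ge0$, $\theta=0$ at $r=0$, and $\theta\to d-2$. Thus $\theta_s(s_1)=\theta_s(s_2)=0$ and $\theta(s_2)<d-2$.

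Set $A=\lambda r^2G$ and $B=r^2Q^{p-1}$ if $\Phi=Q$. Set $A=\lambda_1r^2G$ and $B=0$ if $\Phi=\phi$. With $P=A_s-B_s$, equation \eqref{ric} gives
\[
\theta_s=A-B-\theta(d-2-\theta),\qquad\theta_{ss}=P+(2\theta-d+2)\theta_s .
\]
In particular $P(s_1)=\theta_{ss}(s_1)\le0$. It suffices to show that $P\le0$ on $[s_1,s_2]$. The second equation then keeps $\theta_s$ strictly negative up to and including $s_2$, a contradiction.

If $B=0$, then $P\le0$ follows from the concavity of $\log A$. Now let $\Phi=Q$. At $s_2$ we have $A\ge B>0$, so $A>0$ on $[s_1,s_2]$. On this interval $\log A$ is concave. Also $\log B$ is convex there, because $(\log B)_s=2-(p-1)\theta$ increases.

Assume $A<B$ at $s_1$. Then $\theta(s_1)>d-2$, so $A_s\le B_s<0$ at $s_1$, and therefore $A_s/A<B_s/B$. The concave function $\log(A/B)$ is then negative with negative slope at $s_1$. This contradicts $A\ge B$ at $s_2$.

So $A\ge B$ at both endpoints, and by concavity on all of $[s_1,s_2]$. Hence
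\[
P_s\le\frac{A_s^2}A-\frac{B_s^2}B\le\frac{A_s+B_s}A\,P ,
\]
and $P\le0$ by Gronwall's inequality.
\end{proof}

\begin{lemma}\label{lem:sigma}
For $\Phi=Q$, the equation $-\Delta_Q\sigma+q\sigma=1$ has a solution which satisfies the hypotheses of Lemma \ref{lem:weight}.
\end{lemma}

\begin{proof}
Let $\sigma_R$ solve the equation in $|x|<R$ with the Neumann condition. Since $q>0$, it exists and is radial and positive. The function $\tau=w\sigma_R'$ vanishes at $0$ and $R$, and
\[
\tau'=w(q\sigma_R-1),\qquad(\tau'/w)'=q\tau/w+q'\sigma_R .
\]
As $q'\le0$, $\tau$ has no negative interior minimum. So $0\le\tau\le\int_r^\infty w$. From $\tau\ge0$ near $0$ and $\tau(R)=0$ we get
\[
\frac1{q(0)}\le\sigma_R(0)\le\frac{\int_0^Rw}{\int_0^Rwq}.
\]
Along a sequence $R\to\infty$ the values $\sigma_R(0)$ converge. Then $\sigma_R$ converges locally to a smooth radial solution $\sigma>0$ with $0\le\sigma'\le w^{-1}\int_r^\infty w=O(r)$. Finally $\sigma''=-y\sigma'+q\sigma-1=O(1)$.
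\end{proof}

\begin{proposition}\label{prop:mass}
Let $V=-\lambda G$, with $G$ a log-concave well and $\lambda>\lambda_1$. There is $c_0>0$ such that every compact solution satisfies
\[
\M(U)+4c_0\big(\E(U)-\E(Q_*)\big)\le M_* .
\]
\end{proposition}

\begin{proof}
Let $a$ be the weight given by the $\sigma$ of Lemma \ref{lem:sigma}. It is admissible and $\nabla^2a\ge c_0$, by Lemmas \ref{lem:weight} and \ref{lem:theta}. We have $V=W-Q^{p-1}$ and $2\nabla a\cdot\nabla Q^{p-1}=q(\sigma-\Delta a)$. For $\cN(f)<\infty$, \eqref{gsrep} therefore gives
\begin{align*}
K_a(f)={}&\int4\nabla^2a(Df,\overline{Df})+\int(-\Delta_Q\sigma+q\sigma)|f|^2\\
&+(p-1)\int\Delta a\,\big(\tfrac2{p+1}|f|^{p+1}-Q^{p-1}|f|^2\big).
\end{align*}
The second integral is $\M(f)$. Since $Q$ is a stationary solution, $K_a(Q)=0$ by Lemma \ref{lem:mom}. Subtracting, we obtain
\begin{equation}\label{key}
K_a(f)=\M(f)-M_*+\int4\nabla^2a(Df,\overline{Df})+(p-1)\Delta a\,\mathcal B(f),
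\end{equation}
where
\[
\mathcal B(f)=\tfrac2{p+1}\big(|f|^{p+1}-Q^{p+1}\big)-Q^{p-1}\big(|f|^2-Q^2\big)\ge0
\]
by convexity in $|f|^2$. In the same way $\E(f)-\E(Q)=\int|Df|^2+\mathcal B(f)$. As $(p-1)d>4$, the integral in \eqref{key} is at least $4c_0(\E(f)-\E(Q))$. We conclude by integrating \eqref{key} in $\mu$ and using Lemma \ref{lem:mom}.
\end{proof}

\section{Rigidity}\label{sec:rig}

From now on $d\ge9$. We call a solution \textit{trivial} if each $U(t)$ has the form $e^{\im\vartheta}Q_m$, with $m=\M(U)\le M_*$.

Let $U$ be a compact solution of mass $m>0$, and put $h=e^{-|x|^2}$. Suppose that $\varepsilon\in[0,1]$ satisfies $m\le M_*(V-\varepsilon h)$. Let $\tilde Q$ be the ground state of mass $m$ for the potential $V-\varepsilon h$, with frequency $\omega$. We write
\[
U=z(t)\tilde Q+\eta,\qquad(\eta|\tilde Q)=0,\qquad\Pi g=g-m^{-1}(g|\tilde Q)\tilde Q .
\]
With $R=(|U|^{p-1}-\tilde Q^{p-1})U$, equation \eqref{nls} becomes
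\begin{align}
\im\dot z&=-\omega z+m^{-1}(R+\varepsilon hU|\tilde Q),\label{z}\\
\im\dot\eta&=(-\Delta+V-\varepsilon h+\tilde Q^{p-1})\eta+\Pi(R+\varepsilon hU).\label{eta}
\end{align}
The following bounds are uniform for $V$ in bounded subsets of $\cS$. By Lemma \ref{lem:gs}(2) and \eqref{dim}, $\tilde Q/\sqrt m$ is bounded in $Y\cap L^\infty$, so $\Pi$ is bounded on $Y$. Since $U$ and $\tilde Q$ have the same mass,
\begin{equation}\label{modz}
1-|z|^2=\|\eta\|_2^2/m,\qquad 0\le(1-|z|)\sqrt m\le\|\eta\|_2 .
\end{equation}
Pointwise we have $|R|\le C(|U|+\tilde Q)^{p-1}\big||U|-\tilde Q\big|$ and $\big||U|-\tilde Q\big|\le|\eta|+(1-|z|)\tilde Q$. So \eqref{basic} and Lemmas \ref{lem:gs} and \ref{lem:mom} give
\begin{equation}\label{R}
\|R\|_Y+\|\tilde Q^{p-1}\eta\|_Y\le Cm^{\frac{p-1}2}\|\eta\|_2 .
\end{equation}
The range of $\eta$ is relatively compact, so $\eta$ is nonradiating.

\begin{proposition}\label{prop:rig1}
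Assume {\rm(H1)--(H2)}. For all $V$ in a neighborhood of $V_1$ in $\cS$, every compact solution is trivial.
\end{proposition}

\begin{proof}
Otherwise there are $V_n\to V_1$ and nontrivial compact solutions $U_n$. Their masses $m_n>0$ tend to $0$ by Proposition \ref{prop:small}.

\textit{Step 1: comparison with a ground state.} If $m_n\le M_*(V_n)$, set $\varepsilon_n=0$. Otherwise let $\varepsilon_n>0$ be the least number with $M_*(V_n-\varepsilon_nh)=m_n$; in this case $\omega_n=0$. Since $M_*$ is continuous and $M_*(V_1-\varepsilon h)>0$ for every $\varepsilon>0$, this number exists for large $n$, and $\varepsilon_n\to0$. We decompose $U_n$ as above.

The functions $\phi_n=\tilde Q_n/\sqrt{m_n}$ are bounded in $H^1$ and dominated by $C\jx^{2-d}$, so they are relatively compact in $L^2$. By \eqref{gs}, the $\omega_n$ are bounded and any limit point is a nonnegative normalized eigenfunction of $H_1$ with eigenvalue $\le0$. Hence $\phi_n\to\phi$ in $L^2$, and $|(\eta_n|\phi)|\le o(1)\|\eta_n\|_2$. Lemma \ref{lem:H1}, \eqref{eta} and \eqref{R} give
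\[
\|\eta_n\|_{L^\infty L^2}\le o(1)\|\eta_n\|_{L^\infty L^2}+C\varepsilon_n\sqrt{m_n}.
\]
So, for large $n$ and for every compact solution of mass $m_n$ with potential $V_n$,
\begin{equation}\label{etasmall}
\|\eta_n\|_{L^\infty L^2}\le C\varepsilon_n\sqrt{m_n}.
\end{equation}
If $\varepsilon_n=0$, then $U_n$ is trivial. Therefore $\varepsilon_n>0$ for large $n$.

\textit{Step 2: the excess mass radiates.} Since $d\ge9$, we have $p<2$ and $\frac1p<\frac d{d+4}<1-\frac5{2d}$. H\"older's inequality gives $\|f\|_p\le C\|\jx^{(d-5)/2}f\|_2$. Then $\int\|f\|_p^p\,d\mu_n\le Cm_n^{p/2}$ by Lemma \ref{lem:mom}, where $\mu_n$ is the measure attached to $U_n$. As $\mu_n$ is invariant, we can replace $U_n$ by a solution in its orbit closure for which
\begin{equation}\label{L1}
\int_\R\langle\tau\rangle^{-d/2}\|U_n(\tau/\varepsilon_n)\|_p^p\,d\tau\le Cm_n^{p/2}.
\end{equation}

Let $\zeta_n(\tau)=z_n(\tau/\varepsilon_n)$ and $\beta=(h\phi|\phi)>0$. By \eqref{z} and \eqref{modz}--\eqref{etasmall}, we have $|\zeta_n|\to1$ and $\im\zeta_n'=\beta\zeta_n+o(1)$, uniformly in $\tau$. After multiplying $U_n$ by a constant phase, we get for every $\tau$
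\[
U_n(\tau/\varepsilon_n)/\sqrt{m_n}\to e^{-\im\beta\tau}\phi\quad\text{in }L^2 .
\]

Let $\Psi(\tau)=e^{\im\tau\Delta}e^{-|x|^2/4}$. Then $\|\Psi(\tau)\|_\infty\le\langle\tau\rangle^{-d/2}$ and $\Psi(\tau,0)=(1+\im\tau)^{-d/2}$. We integrate \eqref{test} over $\R$ with the free wave $\Psi(\varepsilon_nt,\sqrt{\varepsilon_n}x)$. Since $U_n$ is nonradiating,
\[
\frac1{\sqrt{m_n}}\iint\big(V_nU_n+N(U_n)\big)(\tau/\varepsilon_n,x)\,\overline{\Psi(\tau,\sqrt{\varepsilon_n}x)}\,dx\,d\tau=0 .
\]
The nonlinear term is $O(m_n^{(p-1)/2})$ by \eqref{L1}. In the other term we use dominated convergence, and obtain
\[
0=\int V_1\phi\,dx\int_\R\frac{e^{-\im\beta\tau}\,d\tau}{(1-\im\tau)^{d/2}}=\frac{2\pi\beta^{d/2-1}e^{-\beta}}{\Gamma(d/2)}\int V_1\phi\,dx .
\]
But $\int V_1\phi=\int\Delta\phi=|S^{d-1}|\lim_{r\to\infty}r^{d-1}\phi'(r)<0$ by (K5), a contradiction.
\end{proof}

For the rest of the section $V=-\lambda G$, with $G$ a log-concave well and $\lambda>\lambda_1$. We use the notation of Section \ref{sec:vir} with $\Phi=Q=Q_*$. The linearization at $Q$ is the $\R$-linear operator $\cL f=(-\Delta+W)f+q\Re f$. Its quadratic form
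\[
\Re(\cL f|f)=\int|Df|^2+q(\Re f)^2
\]
vanishes exactly on $\im\R Q$, and $\cL(\im Q)=0$.

\begin{lemma}\label{lem:liou}
Let $\xi$ be nonradiating, with $(\xi|Q)=0$ and $\im\dot\xi=\cL\xi-\kappa Q$, where $\kappa=(q\Re\xi|Q)/M_*$. Then $\xi=0$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:dd}, applied to time translates, shows that $\xi(\R)$ is relatively compact in $L^2$. It suffices to treat the convolution in time of $\xi$ with a real $C_c^\infty$ function. So we may assume that all time derivatives of $\xi$ have relatively compact range in $L^2$, and then in $H^2$ by the equation.

The function $\zeta=-\im\cL\xi=\dot\xi-\im\kappa Q$ has relatively compact range in $H^2$. Since $\kappa$ is real, $\im\dot\zeta=\cL\zeta$. The virial identity for this equation is $\frac d{dt}J_a(\zeta)=\tilde K_a(\zeta)$, with
\[
\tilde K_a(f)=K_a^0(f)-2\int\nabla a\cdot\nabla W\,|f|^2-2\int\nabla a\cdot\nabla q\,(\Re f)^2 .
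\]
Let $\mu$ be a limit of time averages along $\zeta$. The terms of $\tilde K_a$ containing $\nabla Q^{p-1}$ or $\nabla q$ are nonnegative for radial increasing $a$. For admissible $a$ their integrands are $O(\jx^{d-5}|f|^2)$. Hence the proof of Lemma \ref{lem:mom} gives $\int\cN_0\,d\mu<\infty$ and $\int\tilde K_a\,d\mu=0$ for admissible $a$.

Take $a=a_0$. By \eqref{gsrep},
\[
\tilde K_{a_0}(f)=\int4\nabla^2a_0(Df,\overline{Df})+2a_0'|q'|(\Re f)^2 .
\]
As $\nabla^2a_0>0$ and $q'\not\equiv0$, the closure of $\zeta(\R)$ contains a point of $\im\R Q$. So the conserved quantity $\Re(\cL\zeta|\zeta)$ is zero. Thus $\zeta(t)\in\im\R Q$, that is, $\cL\xi(t)\in\R Q$. Since $(\xi|Q)=0$, we get $\Re(\cL\xi|\xi)=0$, and then $\xi=0$.
\end{proof}

\begin{proposition}\label{prop:rig2}
There is $\delta>0$ such that every compact solution with $\M(U)>M_*-\delta$ is trivial.
\end{proposition}

\begin{proof}
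Suppose not. By Proposition \ref{prop:mass} there are nontrivial compact solutions $U_n$ with masses $m_n\le M_*$, such that $m_n\to M_*$ and $\E(U_n)\to\E(Q)$. We decompose them with $\varepsilon=0$, so that $\tilde Q_n=Q_{m_n}$. Then $\delta_n=\|\eta_n\|_{L^\infty L^2}>0$, and after a time translation $\|\eta_n(0)\|_2\ge\delta_n/2$.

By Lemma \ref{lem:gs}(4), $\tilde Q_n\to Q$ in $H^1$. By Lemma \ref{lem:gs}(2) the convergence holds also in every $L^\alpha$ with $\alpha_1\le\alpha<\infty$. Up to a subsequence and a constant phase, $U_n(0)\to Q$ in $H^1$. By (K1), $z_n(t)\to1$ and $\eta_n(t)\to0$ in $H^1$ for every $t$.

Let $\xi_n=\eta_n/\delta_n$. Its sources are bounded in $L^\infty Y$ by \eqref{R}, so we may assume $\xi_n(t)\wto\xi(t)$ for all $t$. We have
\[
\frac{R_n}{\delta_n}=\Big(\int_0^1N'(z_n\tilde Q_n+s\eta_n)\,ds-\tilde Q_n^{p-1}\Big)\xi_n+\frac{|z_n|^{p-1}-1}{\delta_n}\,z_n\tilde Q_n^p .
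\]
At a fixed time the last term is $O(\|\eta_n(t)\|_2)$ in $Y$, by \eqref{modz}. The coefficients in the parenthesis converge in $Z$ to those of the map $f\mapsto q\Re f$. So the sources in \eqref{eta}, divided by $\delta_n$, converge tightly to $W\xi+q\Re\xi-\kappa Q$, with $\kappa$ as in Lemma \ref{lem:liou}. By Lemma \ref{lem:dd}, $\xi$ is nonradiating and $\|\xi(0)\|_2\ge1/2$. As $(\xi|Q)=0$, this contradicts Lemma \ref{lem:liou}.
\end{proof}

\section{Soliton resolution}\label{sec:end}

By Proposition \ref{prop:comp}, a solution $u$ resolves as soon as all compact solutions of mass $m(u)$ are trivial. Moreover at least one compact solution of mass $m(u)$ exists, with energy at most $\E(u)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take for $\mathcal U$ the neighborhood given by Proposition \ref{prop:rig1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
(1) By Lemma \ref{lem:theta}, \eqref{crit} holds with $V_1=-\lambda_1G$. For $\lambda\le\lambda_1$ its right hand side is nonpositive, because $V-V_1=(\lambda_1-\lambda)G$ is nonincreasing. So $0$ is the only compact solution.

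(2) Proposition \ref{prop:mass} gives $m(u)\le M_*$. It also shows that a compact solution of mass $M_*$ has energy $\E(Q_*)$. Such a solution is trivial by Lemma \ref{lem:gs}(4).

(3) The first statement follows from Proposition \ref{prop:rig2}. By Lemma \ref{lem:gs}(4) and the weak lower semicontinuity of $\M$, there is $\delta'>0$ such that $\E(f)<\E(Q_*)+\delta'$ implies $\M(f)>M_*-\delta$. Hence $\E(u)<\E(Q_*)+\delta'$ implies $m(u)>M_*-\delta$. It remains to replace $\delta$ by $\min\{\delta,\delta'\}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBL} R. Benguria, H. Brezis, E. H. Lieb, The Thomas--Fermi--von Weizs\"acker theory of atoms and molecules, Comm. Math. Phys. 79 (1981).
\bibitem{Caz} T. Cazenave, \textit{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CL} E. A. Coddington, N. Levinson, \textit{Theory of ordinary differential equations}, McGraw--Hill, 1955.
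\bibitem{CM15} S. Cuccagna, M. Maeda, On small energy stabilization in the NLS with a trapping potential, Anal. PDE 8 (2015).
\bibitem{CM17} S. Cuccagna, M. Maeda, On nonlinear profile decompositions and scattering for a NLS--ODE model, arXiv preprint (2017).
\bibitem{GV} J. Ginibre, G. Velo, Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations, J. Math. Pures Appl. 64 (1985).
\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves, Int. Math. Res. Not. (2004).
\bibitem{HJW} A. Hassell, Q. Jia, X. Wu, Scattering in spacetime cones for the nonlinear Schr\"odinger equation, arXiv:2610.29265.
\bibitem{Hong} Y. Hong, Scattering for a nonlinear Schr\"odinger equation with a potential, Commun. Pure Appl. Anal. 15 (2016).
\bibitem{KMM} M. Kowalczyk, Y. Martel, C. Mu\~noz, Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space, J. Amer. Math. Soc. 30 (2017).
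\bibitem{LL} E. Lenzmann, M. Lewin, Dynamical ionization bounds for atoms, Anal. PDE 6 (2013); arXiv:1207.6898.
\bibitem{Lions} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 2, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).
\bibitem{LS} B. Liu, A. Soffer, The large time asymptotics of nonlinear multichannel Schr\"odinger equations, arXiv:2501.07732.
\bibitem{Martel} Y. Martel, Linear problems related to asymptotic stability of solitons of the generalized KdV equations, SIAM J. Math. Anal. 38 (2006).
\bibitem{Nak} K. Nakanishi, Global dynamics below excited solitons for the nonlinear Schr\"odinger equation with a potential, J. Math. Soc. Japan 69 (2017).
\bibitem{RS} M. Reed, B. Simon, \textit{Methods of modern mathematical physics IV}, Academic Press, 1978.
\bibitem{SW} A. Soffer, M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136 (1999).
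\bibitem{Tao07} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, Dyn. Partial Differ. Equ. 4 (2007).
\bibitem{Tao08} T. Tao, A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential, Dyn. Partial Differ. Equ. 5 (2008); arXiv:0805.1544.
\end{thebibliography}

\end{document}
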